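# The best constant in the strong quantitative isoperimetric inequality in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hensel and Laux proved that the isoperimetric deficit controls a calibration excess, with an unspecified constant $C(n)$. We show that the best constant is $(1+o(1))\,n/\log 4$. For the Fusco–Julin inequality we find the best constant exactly in all sufficiently large dimensions: it is $(2-2^{1-1/n})^{-1}$. In every dimension we prove a global estimate that retains the sharp local constant of Hensel and Laux and has optimal dependence on $n$. It implies that the best constant in the quantitative isoperimetric inequality for the Fraenkel asymmetry grows exactly linearly in $n$.

## 1. Introduction

Let $n\ge2$, $m=n-1$ and $q=m/n$. Let $B$ be the unit ball of $\mathbb R^n$ and $\omega_n=|B|$. All sets have finite volume and finite perimeter. We normalize
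$$dV=\frac{dx}{\omega_n},\qquad ds=\frac{d\mathcal H^{n-1}|_{\partial^*F}}{n\omega_n},\qquad P(F)=\int ds ,$$
so the isoperimetric inequality reads $P\ge V^q$. Write $r=|x|$, $\theta=x/r$, and $\nu_r=\nu\cdot\theta$, where $\nu$ is the outer normal. Put $\zeta(r)=(1-(1-r)^2)_+$. For $V(F)=1$ define
$$D(F)=P(F)-1,\qquad \alpha(F)=\tfrac12\min_y V\big(F\triangle(B+y)\big)\in[0,1),$$
$$E(F)=\int(1-\zeta(r)\nu_r)\,ds,\qquad \mathcal E(F)=\inf_yE(F-y),\qquad 
\mathcal O(F)=\inf_y\frac12\int\Big|\nu-\frac{x-y}{|x-y|}\Big|^2ds .$$
Up to normalization, $\alpha$ is the Fraenkel asymmetry, $E$ is the relative energy of Hensel and Laux, and $\mathcal O$ is the squared oscillation index of Fusco and Julin. Let $C_{\rm Fr}(n)$, $C_{\rm FJ}(n)$, $C_{\rm HL}(n)$ be the best constants in
$$\alpha^2\le C_{\rm Fr}D,\qquad \mathcal O\le C_{\rm FJ}D,\qquad \mathcal E\le C_{\rm HL}D .$$

### Previous results

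Fusco, Maggi and Pratelli [FuMP] proved $C_{\rm Fr}<\infty$. Figalli, Maggi and Pratelli [FiMP] gave an explicit polynomial bound, valid also for anisotropic perimeters. In that setting Segal [S] lowered the order to $n^7$. Harutyunyan [H] obtained $n^6$ for convex sets and $n^5$ for symmetric convex sets.

Fusco and Julin [FJ] proved $C_{\rm FJ}<\infty$. Hensel and Laux [HL, Theorem 1] proved $C_{\rm HL}<\infty$. Both proofs use compactness and give no bound on the constant.

Hensel and Laux also proved a local theorem [HL, Theorem 2]: if $F\subset B_R$ has barycenter $0$ and $E(F)\le\varepsilon(n,R,\gamma)$, then $E\le(2+\gamma)D$. The constant $2$ is sharp. Guerra, Machado and Ramos [GMR] verified that the threshold is computable.

Stability with optimal dimensional dependence is known for the Gaussian isoperimetric inequality [BBJ] and for the Sobolev inequality [DEFFL]; see also [ZZ]. To my knowledge, the order of growth was not known for any of the three constants above.

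### New results

**Theorem 1.** There is an absolute constant $C$, and for each $\gamma\in(0,1)$ there are $C_\gamma,c_\gamma>0$ depending only on $\gamma$, such that the following hold for all $n\ge2$ and all $F$ with $V(F)=1$.

(a) $\displaystyle \mathcal E(F)\le\Big(2+\gamma+\frac{C_\gamma}{\alpha(F)^{-1/n}-1}\Big)D(F)$, where the fraction is $0$ if $\alpha(F)=0$.

(b) $\alpha(F)^2+\mathcal O(F)+\mathcal E(F)\le C\,n\,D(F)$.

(c) If $F\subset B_R$ with $R\ge2$, $\int_Fx\,dx=0$ and $E(F)\le c_\gamma^{\,n}R^{-2}$, then $E(F)\le(2+\gamma)D(F)$.

Parts (a) and (b) need no smallness or boundedness assumption. The constants in Theorem 1 are computable.

**Theorem 2.** As $n\to\infty$,
$$C_{\rm HL}(n)=(1+o(1))\frac n{\log4}.$$
Moreover, there is $n_0$ such that $C_{\rm FJ}(n)=(2-2^{1-1/n})^{-1}$ for all $n\ge n_0$. That is, for $n\ge n_0$ and $|F|=|B|$,
$$\mathcal H^{n-1}(\partial^*F)-\mathcal H^{n-1}(\partial B)\ \ge\ \big(1-2^{-1/n}\big)\inf_y\int_{\partial^*F}\Big|\nu-\frac{x-y}{|x-y|}\Big|^2d\mathcal H^{n-1}.$$
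The constant is optimal, and equality holds only for balls.

I do not compute $n_0$, and I do not know whether the formula holds in low dimensions.

### Sharpness

Let $F$ consist of two distant balls of volumes $1-v$ and $v\le\frac12$. Then
$$\alpha=v,\qquad \mathcal E\ge v^q,\qquad D=(1-v)^q+v^q-1\le v^q-qv.$$
Also $\mathcal O\to v^q$ as the distance tends to infinity, by (3) below. Taking $v=\frac12$ gives
$$C_{\rm HL}(n),\ C_{\rm FJ}(n)\ge\frac1{2-2^q}\sim\frac n{\log 4},\qquad C_{\rm Fr}(n)\ge\frac n4. \tag{1}$$
So the order $n$ in (b) is optimal for each of the three terms. For general $v$,
$$\frac{\mathcal E}{D}\ge\frac1{1-qv^{1/n}}\ge\frac1{3(\alpha^{-1/n}-1)},$$
so the last term in (a) has the right size.

The threshold in (c) must be exponentially small. Take a centered ball of volume $1-2(3/4)^n$ and two balls of radius $3/4$ centered at $\pm3e_1$. For $n\ge10$ this set has $3D<E\le8(3/4)^{n-1}$, where the upper bound follows from (5) below.

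### Method

The local analysis uses Fuglede's spectral gap [F] and the ray-averaged height function of [HL]. From [DEFFL] I take the strategy of treating small and large deviations separately, and of passing from local to global by a continuous rearrangement. The main additional device is a radial map that turns a part of $F\triangle B$ into a set of small volume with controlled excess.

Theorem 2 rests on a concentration-compactness decomposition, in the spirit of P.-L. Lions, in which the dimension tends to infinity. Vanishing is excluded using the transport proof of isoperimetry, which goes back to Gromov and was quantified in [FiMP].

## 2. Identities and radial maps

For standard facts on sets of finite perimeter see [AFP, M]. We use the coordinates $(t,\theta)$ with $t=r^m$. Let $\sigma$ be the uniform probability measure on $S^{m}$, and put
$$d\lambda=dt\,d\sigma=\frac qr\,dV,\qquad dX=(1-\nu_r)\,ds .$$
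For a scalar $k(t,\theta)$ and a field $Y(t,\theta)\perp\theta$, the Gauss–Green formula reads
$$\int(k\nu_r+Y\cdot\nu)\,ds=\int_F\Big(\partial_t(tk)+\frac1m\operatorname{div}_SY\Big)d\lambda. \tag{2}$$
It holds for Lipschitz fields compactly supported in $\mathbb R^n\setminus\{0\}$. By cutting off, it also holds when $Y=0$ and $k$ is a bounded Lipschitz function of $r$.

Taking $k=1$ gives $X(\mathbb R^n)=P(F)-\lambda(F)$. Hence, as in [FJ],
$$\mathcal O=P-\Gamma,\qquad \Gamma(F):=\sup_y\ q\int_F\frac{dV(x)}{|x-y|}. \tag{3}$$
The functional $\Gamma$ scales like $P$.

Let $V(F)=1$. Then $\int(\chi_F-\chi_B)\,r\,d\lambda=0$, so
$$D=X(\mathbb R^n)-\int_{F\triangle B}|r-1|\,d\lambda. \tag{4}$$
Taking $k=\zeta$ in (2) gives $\int\zeta\nu_r\,ds=\int_F(q-w)\,dV$, where $w=\frac{n+1}n(r-1)$ for $r<2$ and $w=q$ for $r\ge2$. Subtracting the same formula for $B$ yields the relative energy identity of [HL]:
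$$E=D+\int_{F\triangle B}|w|\,dV. \tag{5}$$
We also have
$$\mathcal O\le2\mathcal E,\qquad \mathcal O\le 1+D,\qquad \mathcal E\le1+D. \tag{6}$$
The first bound follows from $1-\nu_r\le2(1-\zeta\nu_r)$. The others follow by letting $|y|\to\infty$.

For any set $G$ with $V(G)\le\rho^n$,
$$\int_{\partial^*G}(1-\nu_r)\,ds\ge\int_G\Big(\frac r\rho-1\Big)_+d\lambda. \tag{7}$$
Indeed, by monotonicity in $\rho$ and scaling we may assume $V(G)=\rho=1$. Then (7) follows from (4) and $D\ge0$.

**Radial maps.** Let $\psi$ be a smooth diffeomorphism between open subintervals of $(0,\infty)$, and let $\Phi(t,\theta)=(\psi(t),\theta)$. Put $a=\psi/t$ and $b=|\psi'|$. The cofactor matrix of $\nabla\Phi$ has radial eigenvalue $a$ and tangential eigenvalue $\psi'$. By the change of variables formula [M, §17.1], passing from a set to its image transforms
$$\begin{gathered}
r\mapsto a^{1/m}r,\qquad d\lambda\mapsto b\,d\lambda,\qquad dV\mapsto a^{1/m}b\,dV,\\
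ds\mapsto\sqrt{a^2\nu_r^2+b^2(1-\nu_r^2)}\,ds,\qquad \nu_r\,ds\mapsto\operatorname{sgn}(\psi')\,a\nu_r\,ds .
\end{gathered} \tag{8}$$
With $M=\max(a,b^2/a)$, we have
$$\sqrt{a^2z^2+b^2(1-z^2)}-az\le M(1-z)\qquad(|z|\le1). \tag{9}$$
To see this, note that $az+M(1-z)\ge a>0$, and that its square is at least $a^2z^2+aM(1-z^2)$.

## 3. A local estimate, uniform in the dimension

In Sections 3 and 4, $C$ denotes absolute constants, and $c_\tau,C_\tau$ denote positive constants depending only on a parameter $\tau$. They may change from line to line. We assume $0<\tau\le\tau_0$, where $\tau_0$ is a small absolute constant.

Let $V(F)=1$. Split space into
$$\Omega_-=\{t\le e^{-\tau}\},\qquad\Omega_0=\{|\log t|<\tau\},\qquad\Omega_+=\{t\ge e^\tau\}.$$
For $i\in\{-,0,+\}$ set
$$X_i=X(\Omega_i),\qquad W_i=\int_{(F\triangle B)\cap\Omega_i}|r-1|\,d\lambda .$$
Let $T_\pm=V((F\triangle B)\cap\Omega_\pm)$ and $T=T_-+T_+$. Finally, put
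$$J=J(F)=\int_{F\triangle B}\min\Big(1,\frac{|\log t|}\tau\Big)dV,\qquad \Lambda=J^{-1/n}-1,\qquad h(\theta)=\int_{e^{-\tau}}^{e^\tau}(\chi_F-\chi_B)\,dt .$$
Note that $W_0+T\le J$ and $|h|\le2\tau$.

**Proposition 3.** There is $\varepsilon_\tau>0$, independent of $n$, with the following property. If $0<J\le\varepsilon_\tau$ and
$$n\Big|\int h\,\theta\,d\sigma\Big|^2\le\tau(W_0+T), \tag{10}$$
then
$$E\le\big(2+C\tau+C_\tau/\Lambda\big)D\qquad\text{and}\qquad J\le C_\tau nD .$$

*Proof.* We have $m\Lambda\ge\frac12\log(1/\varepsilon_\tau)$. We choose $\varepsilon_\tau\le\tau$ last, so that $m\Lambda$ is as large as needed in terms of $\tau$.

**Step 1: two radial maps.** Consider the following two choices of $\psi$ on an interval $I$.

- *Outer map:* $I=(1,\infty)$ and $\psi=t(1-t^{-1/2})^4$. Here $a=(1-t^{-1/2})^4$, $b=\sqrt a\,(1-1/t)\ge a$, and $M=(1-1/t)^2\le\min(1,\log^2t)$.
- *Inner map:* $I=(\frac12,1)$ and $\psi=(1-t)^2$. Here $b=2(1-t)$ and $M\le4$.

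Let $G=\Phi\big((F\triangle B)\cap\{t\in I\}\big)$. In both cases $a\le1$ and $b\le\min(1,2|\log t|)$, so $V(G)\le J$.

The unit sphere collapses to the origin, which carries no perimeter. For the inner map, the part of $\partial^*G$ on $\{t=\frac14\}$ has normal $\theta$, so it contributes nothing to the left side of (7). Also for the inner map, the sign of $\psi'$ cancels the sign change caused by passing to the complement of $F$. Thus (7) with $\rho=J^{1/n}$, together with (8) and (9), gives in both cases
$$\int_{(F\triangle B)\cap\{t\in I\}}\big(\psi^{1/m}(1+\Lambda)-1\big)_+\,b\,d\lambda\le\int_{\{t\in I\}}M\,dX. \tag{11}$$

**Step 2: the outer region.** Use the outer map. Since $b\ge a$, the integrand on the left of (11) is at least
$$a\big(a^{1/m}r(1+\Lambda)-1\big)=(r-1)+a^{1+1/m}r\Lambda-ra(1-a^{1/m})-(1-a)(r-1).$$
The two negative terms are controlled by
$$a(1-a^{1/m})\le\frac{a\log(1/a)}m\le\frac1m,\qquad (1-a)\Big(1-\frac1r\Big)\le\frac{4\log t}{m\sqrt t}\le\frac3m .$$
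On $\Omega_+$ we have $a\ge c_\tau$. As $m\Lambda$ is large, the integrand there is at least $r-1+c_\tau\Lambda r$. Since $r\,d\lambda=q\,dV$, we obtain
$$W_++c_\tau\Lambda T_+\le X_++\tau^2X_0. \tag{12}$$

**Step 3: the inner region.** Use the inner map. For $\frac12<t\le e^{-\tau}$ we have $\psi,b\ge c_\tau$, and therefore
$$\psi^{1/m}(1+\Lambda)-1\ge\psi\Lambda-\tfrac1m\log(1/\psi)\ge c_\tau\Lambda .$$
Let $u(t)=\sigma\{\theta:(t,\theta)\notin F\}$. By (11), a set of $t_1\in(\frac12,\frac34)$ of positive measure satisfies
$$u(t_1)+\int_{1/2}^{e^{-\tau}}u\,dt\le\frac{C_\tau}\Lambda(X_-+X_0). \tag{13}$$
Let $H=\{t<t_1\}\setminus F$. For almost every $t_1$, the reduced boundary of $H$ consists, up to a null set, of two pieces. One is $\partial^*F\cap\{t<t_1\}$, with normal $-\nu$. The other is a spherical piece of normalized area $t_1u(t_1)$, with normal $\theta$. Fix such a $t_1$ satisfying (13).

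Apply (2) to $H$ with $k=1-qr$. We have $\partial_t(tk)=1-r$ and $tk\le\frac1n$. Also $0\le k\le1$ on $B$, and $-\nu_r\le\frac12(1-\nu_r)$. Hence
$$\int_H(1-r)\,d\lambda\le\frac{u(t_1)}n+\frac12X_- .$$
Applying (2) to $H$ with $k=1$ gives $\int_{\partial^*F\cap\{t<t_1\}}\nu_r\,ds\le u(t_1)$. Thus $P(H)\le X_-+2u(t_1)$. Since $V(H)\le J$, the isoperimetric inequality gives
$$V(H)\le\frac{P(H)}{1+\Lambda}\le\frac{X_-}\Lambda+2u(t_1).$$
On $\{t_1<t\le e^{-\tau}\}$ we have $1-r\le1/m$ and $dV\le2\,d\lambda$. Combining these bounds with (13), and using that $m\Lambda$ is large,
$$W_-\le\tfrac12X_-+\tau(X_-+X_0),\qquad T_-\le\frac{C_\tau}\Lambda(X_-+X_0). \tag{14}$$

**Step 4: the shell.** Let $h_0$ and $h_1$ be the components of $h$ in the spherical harmonics of degrees $0$ and $1$. The volume constraint gives $h_0=q(T_--T_+)-W_0$, so $|h_0|\le W_0+T\le\tau$. The left side of (10) equals $\|h_1\|_2^2$. Hence
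$$h_0^2\le\tau(W_0+T),\qquad \|h_1\|_2^2\le\tau(W_0+T). \tag{15}$$

Solve $-\Delta_Sf=h-h_0$ on $S^m$, and put $N=\|h-h_0\|_2^2$. Then $f\in C^1\cap W^{2,2}$. The first two positive eigenvalues of $-\Delta_S$ are $m$ and $2n$, so
$$\|\nabla f\|_2^2\le\frac N{2n}+\frac{\|h_1\|_2^2}m .$$
Moreover $\|\nabla f\|_\infty\le C\tau$. For $m=1$ this follows by integrating $f''$. For $m\ge2$ the sphere has Ricci curvature at least $1$, so the reverse local Poincaré inequality [BGL, Theorem 4.7.2] gives
$$|\nabla e^{s\Delta_S}h|\le(e^{2s}-1)^{-1/2}\|h\|_\infty .$$
Integrating over $s>0$ proves the bound.

Put $Y=-\frac{2n}m\nabla f$ and $g=(\frac12+\tau)|Y|^2$. Since $|Y|\le C\tau$ and $\tau$ is small, $|Y+(1-g/t)\theta|\le1$ on $\Omega_0$. Therefore
$$1-\nu_r\ge Y\cdot\nu-\frac gt\,\nu_r\qquad\text{on }\partial^*F\cap\Omega_0 .$$
Let $\chi(t)$ be trapezoidal cutoffs increasing to the indicator of $(e^{-\tau},e^\tau)$. Apply (2) to the field $\chi Y$, and separately to $k=g\chi/t$. This is justified by approximating $f$ by smooth functions in $C^1\cap W^{2,2}$. Since $\int\operatorname{div}_SY\,d\sigma=0$ and $\int(\chi')_+dt=1$, we get in the limit
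$$\int_{\Omega_0}Y\cdot\nu\,ds=\frac1m\int h\operatorname{div}_SY\,d\sigma=\frac{2n}{m^2}N,\qquad\int_{\Omega_0}\frac gt\,\nu_r\,ds\le\int g\,d\sigma .$$
It follows that
$$X_0\ge(1-2\tau)\frac n{m^2}N-\frac{16}m\|h_1\|_2^2. \tag{16}$$

Call $\theta$ *good* if $t\mapsto\chi_F(t,\theta)$ is essentially nonincreasing on $(e^{-\tau},e^\tau)$. On a good ray, $(F\triangle B)\cap\Omega_0$ is the $t$-interval between $1$ and $1+h(\theta)$. The integral of $|t-1|$ over it is $h^2/2$. On any other ray the corresponding integral is at most $C\tau^2$.

Almost every ray that is not good contains an upward jump of $\chi_F$. By (2), the distributional derivative $\partial_t\chi_F$ is $-t^{-1}\nu_r\,ds$. By one-dimensional slicing [AFP, §3.11], these rays therefore have $\sigma$-measure at most $\int_{\Omega_0}t^{-1}(\nu_r)_-\,ds\le X_0$.

Since $|r-1|\le e^\tau|t-1|/m$ on $\Omega_0$, we conclude that
$$W_0\le\frac{e^\tau}m\Big(\frac{N+h_0^2}2+C\tau^2X_0\Big).$$
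By (15) and (16), $\frac{2n}mW_0\le(1+C\tau)X_0+\frac{C\tau}m(W_0+T)$. Absorbing the $W_0$ term gives
$$W_0\le\Big(\frac m{2n}+C\tau\Big)X_0+\frac Tm. \tag{17}$$

**Step 5: conclusion.** By (4), $D=\sum_i(X_i-W_i)$. Insert (12), (14) and (17). As $m\Lambda$ is large, $T_+/m$ is absorbed by $c_\tau\Lambda T_+$, and $T_-/m\le\tau(X_-+X_0)$. Thus
$$D\ge c_\tau\Lambda T_++\frac14X_-+\Big(\frac{n+1}{2n}-C\tau\Big)X_0 .$$
Together with (14), this gives $T\le C_\tau D/\Lambda$, and so $T/m\le\tau D$. Then (17) gives
$$W_0\le\Big(\frac m{n+1}+C\tau\Big)D .$$
On $\Omega_0$ we have $|w|\,dV=\frac{n+1}m\,r|r-1|\,d\lambda$, and $|w|\le\frac32$ everywhere. So (5) yields
$$E\le D+e^\tau\frac{n+1}mW_0+\frac32T\le\big(2+C\tau+C_\tau/\Lambda\big)D .$$
Finally, $J\le CmW_0/\tau+T\le C_\tau nD$. ∎

## 4. Proof of Theorem 1

Fix $\tau=\tau(\gamma)$ so that $C\tau\le\gamma/2$ in Proposition 3. Put $\alpha_\tau=\min(\varepsilon_\tau/2,1/4)$. Parts (a) and (b) are trivial if $\alpha=0$.

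**The case $0<\alpha\le\alpha_\tau$.** Let $U(x)=\max(-1,\min(1,\tau^{-1}\log t))$. Then
$$J(F-y)=\int_FU(x-y)\,dV-\int_BU\,dV .$$
The function $U-1$ is Lipschitz, nonpositive and compactly supported. Hence $y\mapsto J(F-y)$ is $C^1$ and attains its minimum. Translate $F$ so that the minimum is at $0$. Then $J\le2\alpha$, and
$$0=\int_F\nabla U\,dV=\frac n\tau\int h\,\theta\,d\sigma .$$
So Proposition 3 applies. Because $\alpha\le\frac14$,
$$\Lambda\ge(2\alpha)^{-1/n}-1\ge\tfrac13(\alpha^{-1/n}-1)\ge\frac1{3n}.$$
This proves (a), and also $\mathcal E\le C_\tau nD$. Furthermore,
$$2\alpha\le V(F\triangle B)\le V\big(\{|\log t|<\sqrt J\}\big)+\sqrt J\le C\sqrt J .$$
Hence $\alpha^2\le C_\tau nD$.

**The case $\alpha>\alpha_\tau$.** For a half-space $H$, let $\bar F$ be the reflection of $F$ in $\partial H$. The polarization of $F$ is
$$F^H=((F\cup\bar F)\cap H)\cup(F\cap\bar F).$$
We use two standard facts [BS, VS]. Polarization preserves volume and does not increase perimeter. Also, a suitable sequence of iterated polarizations of $F$ converges in $L^1$ to a ball.

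For $H_s=\{x\cdot e\le s\}$, the map $s\mapsto F^{H_s}$ is continuous in $L^1$ and tends to $F$ as $s\to+\infty$. So each polarization step can be joined to its starting set by a continuous path of sets of volume $1$ and no larger perimeter. The asymmetry is continuous in $L^1$. Hence there is $F'$ with
$$V(F')=1,\qquad \alpha(F')=\alpha_\tau,\qquad D(F')\le D(F).$$

By the first case, $nD(F)\ge c_\tau$. By (6), $\alpha^2+\mathcal E\le2+D\le C_\tau nD$. Since $\alpha^{-1/n}-1\le1/(\alpha_\tau n)$, part (a) follows in this case too.

Taking $\gamma=\frac12$ in the two cases and using $\mathcal O\le2\mathcal E$ proves (b).

**Part (c).** We may assume $J>0$. The barycenter condition reads $\int(\chi_F-\chi_B)r^2\theta\,d\lambda=0$. It gives
$$\Big|\int h\theta\,d\sigma\Big|\le3W_0+RT\le2R(W_0+T).$$
So (10) holds as soon as $4nR^2J\le\tau$.

Since $\min(1,|\log t|/\tau)\le C_\tau n|w|$, identity (5) gives $J\le C_\tau nE\le C_\tau nc_\gamma^{\,n}R^{-2}$. If $c_\gamma$ is small enough, then for all $n\geq 2$ we have $J\le\varepsilon_\tau$, $4nR^2J\le\tau$ and $C_\tau/\Lambda\le\gamma/2$. Proposition 3 gives (c). ∎

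We record a consequence. For sets $F_n\subset\mathbb R^n$ with $V(F_n)=1$ and $n\to\infty$,
$$nD(F_n)\to0\quad\Longrightarrow\quad\mathcal E(F_n)+\mathcal O(F_n)\le o(1)\,nD(F_n). \tag{18}$$
Indeed, (b) gives $\alpha(F_n)\to0$. Now use (a), (6) and $\alpha^{-1/n}-1\ge\frac1n\log\frac1\alpha$.

## 5. Sets with deficit of order $1/n$

Put
$$S(F)=n\big(P(F)-V(F)\big),\qquad \phi(v)=v\log(1/v).$$
The isoperimetric inequality gives
$$S(F)\ge n\big(V(F)^q-V(F)\big)\ge\phi(V(F)). \tag{19}$$
In particular $S\ge0$ when $V\le1$. When $V=1$ we have $S=nD$.

**Lemma 4 (no vanishing).** For $K,\eta>0$ there is $c=c(K,\eta)>0$, independent of $n$, with the following property. If $\eta\le V(F)\le1$ and $S(F)\le K$, then $V(F\cap B_{1+\eta}(y))\ge c$ for some $y$.

*Proof.* After dilating $F$ and replacing $K$ by $K/\eta$, we may assume $V(F)=1$.

By the Brenier–McCann theorem (see [FiMP]), there is a convex $1$-Lipschitz function $\varphi$ on $\mathbb R^n$ whose gradient transports $V|_F$ to $V|_B$. The absolutely continuous part $A$ of its Hessian satisfies $\det A=1$ a.e. on $F$.

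Let $\varphi_j$ be mollifications of $\varphi$, and let $A_j=\nabla^2\varphi_j\ge0$. Then $A_j\to A$ a.e. By Gauss–Green,
$$\int_F\operatorname{tr}A_j\,dV\le nP(F)\le n+K .$$
Let $\Theta=\operatorname{tr}A-n$. Fatou's lemma gives $\int_F\Theta\,dV\le K$.

If $a_i$ are the eigenvalues of $A$, then $\Theta=\sum_i\vartheta_i$ with $\vartheta_i=a_i-1-\log a_i\ge0$. The elementary inequality $|a_i-1|\le\vartheta_i+\sqrt{2\vartheta_i}$ gives
$$\|A-\mathrm{Id}\|\le\Theta+\sqrt{2\Theta}$$
in the Hilbert–Schmidt norm. Apply Fatou's lemma to $\operatorname{tr}A_j-\|A_j-\mathrm{Id}\|\ge-\sqrt n$. Its limit is at least $n-\sqrt{2\Theta}$, so
$$\limsup_j\int_F\|A_j-\mathrm{Id}\|\,dV\le K+\sqrt{2K}.$$
Hence, for some $j$, the smooth map $z(x)=x-\nabla\varphi_j(x)$ satisfies
$$|z(x)-x|\le1,\qquad\int_F\|\nabla z\|\,dV\le K':=K+\sqrt{2K}+1 .$$

Let $g$ be a standard Gaussian vector in $\mathbb R^n$, let $\ell>0$, and put
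$$k_g(x)=\exp\Big(\frac{g\cdot z(x)}\ell-\frac{|z(x)|^2}{2\ell^2}\Big).$$
Gaussian integration gives
$$\mathbb E\,k_g=1,\qquad\mathbb E|\nabla k_g|\le\frac{\|\nabla z\|}\ell,\qquad\mathbb E\sqrt{k_g(x)k_g(x')}=e^{-|z(x)-z(x')|^2/(8\ell^2)} .$$
The sharp Sobolev inequality in $BV$, applied to $k_g\chi_F$, states
$$N_g:=\Big(\int_Fk_g^{1/q}dV\Big)^q\le\int k_g\,ds+\frac1n\int_F|\nabla k_g|\,dV .$$
So $\mathbb EN_g\le1+(K+K'/\ell)/n$. Hölder's inequality, first in $x$ and then in $g$, gives
$$1=\mathbb E\int_Fk_g\,dV\le\Big[\mathbb E\Big(\int_F\sqrt{k_g}\,dV\Big)^2\Big]^{\frac1{n+1}}\big(\mathbb EN_g\big)^{\frac n{n+1}} .$$
(This is a Hölder analogue of the bound for the entropy of a mixture in [KT].) Therefore
$$e^{-K-K'/\ell}\le\int_F\!\int_Fe^{-|z(x)-z(x')|^2/(8\ell^2)}\,dV\,dV\le\sup_yV(F\cap B_{1+\eta}(y))+e^{-\eta^2/(8\ell^2)} .$$
The last step holds because $|z(x)-z(x')|<\eta$ implies $x'\in B_{1+\eta}(z(x))$. For small $\ell=\ell(K,\eta)$, the final term is at most half of the left side. ∎

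**Lemma 5 (cheap cuts).** Let $K,\eta,\varepsilon>0$, and let $n$ be large in terms of them. If $V(F)\le1$, $S(F)\le K$ and $y\in\mathbb R^n$, then for some $r\in(1+\eta,1+2\eta)$,
$$S(F\cap B_r(y))+S(F\setminus B_r(y))\le S(F)+\varepsilon .$$

*Proof.* Take $y=0$. For a.e. $r$ the left side equals $S(F)+2\frac d{dr}V(F\cap B_r)$.

Suppose the lemma fails for sets $F_n$ along a sequence $n\to\infty$. Let $\mu_n$ be the image of $V|_{F_n}$ under $x\mapsto|x|$. Along a subsequence, $\mu_n\to\mu$ weakly on the compact interval $[0,\infty]$. The limit has mass at most $1$, and $\mu\ge\frac\varepsilon2\,dr$ on $(1+\eta,1+2\eta)$.

Fix finitely many smooth positive functions $k_j(r)$, constant near $0$ and near $\infty$, with $\sum_jk_j=1$. For large $n$, the function $\psi_j=t\,k_j(r)$ defines a radial diffeomorphism $\Phi_j$ of $\mathbb R^n$, with $a=k_j$ and $b=k_j+rk_j'/m$. By (8), its area and volume factors are, uniformly in $x$,
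$$k_j+\frac{rk_j'}m(1-\nu_r^2)+O(n^{-2})\qquad\text{and}\qquad k_j+\frac{rk_j'-\phi(k_j)}m+O(n^{-2}).$$
Since $\sum_jk_j'=0$ and $P(F_n)$ is bounded,
$$\sum_jS(\Phi_j(F_n))=S(F_n)+\sum_j\int\phi(k_j)\,d\mu_n+O(1/n).$$
Using (19) and letting $n\to\infty$,
$$\sum_j\phi\Big(\int k_j\,d\mu\Big)\le K+\sum_j\int\phi(k_j)\,d\mu .$$

Partition $[0,\infty]$ into intervals $I_j$, namely $[0,1+\eta)$, $[1+2\eta,\infty]$, and $L$ equal half-open intervals in between. Let the $k_j$ converge pointwise to their indicators. Dominated convergence gives $\sum_j\phi(\mu(I_j))\le K$.

Each of the $L$ middle intervals has mass at least $\varepsilon\eta/(2L)$, and at most two of them have mass above $1/e$. The function $\phi$ is nonnegative on $[0,1]$ and increasing on $[0,1/e]$. Hence $K\ge(L-2)\,\phi(\varepsilon\eta/(2L))$, which is false for large $L$. ∎

**Proposition 6.** Let $F_n\subset\mathbb R^n$, along a sequence $n\to\infty$, satisfy $V(F_n)=1$ and $nD(F_n)\to d\in(0,\infty)$. Then, along a subsequence, there is $p\in(0,1]$ with
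$$\limsup\mathcal E(F_n)\le1-p,\qquad\limsup\mathcal O(F_n)\le1-p,\qquad(1-p)\log4\le d. \tag{20}$$
If $(1-p)\log4=d$, then $p=\frac12$ and $d=\log2$. In that case $F_n$ contains two disjoint subsets of volume $\frac12+o(1)$, each lying in a ball of radius $1+o(1)$.

*Proof.* Fix $\eta\in(0,1)$. Let $K=d+2$, let $c=c(K,\eta)$ be as in Lemma 4, and let $\varepsilon=c\eta$. Take $n$ large.

Start from $F_n$. As long as the remaining set has volume at least $\eta$, use Lemmas 4 and 5 to cut off a piece of volume at least $c$ that lies in a ball of radius $1+2\eta$. There are at most $1/c$ steps, so the sum of $S$ over all pieces increases by at most $\eta$. Since $S\ge0$, every remainder has $S\le K$, and the lemmas remain applicable.

Now let $\eta\to0$ slowly with $n$, and use (19). We obtain $\eta_n\to0$ and finite partitions $F_n=G^0\cup G^1\cup G^2\cup\cdots$, with volumes $p_i=V(G^i)$, such that
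$$p_0\le\eta_n,\qquad G^i\subset B_{1+\eta_n}(y^i)\ \ (i\ge1),\qquad\sum_{i\ge0}\phi(p_i)\le d+o(1).$$
Order the pieces so that $p_1\ge p_2\ge\cdots$, allowing empty pieces. Pass to a subsequence with $p_1\to p$.

The sum $\sum_i\phi(p_i)$ is at least $-\log\max(p_1,\eta_n)$. By subadditivity of $\phi$, it is also at least $\phi(p_1)+\phi(1-p_1)$. So $p>0$ and
$$d\ge\max\{\log(1/p),\ \phi(p)+\phi(1-p)\}\ge(1-p)\log4 .$$
For the last inequality, use the first entry when $p\le\frac12$, and the concavity of the second when $p\ge\frac12$. The inequality is strict unless $p\in\{\frac12,1\}$.

Use $y^1$ as the center. Then $\Gamma(F_n)\ge qp_1/(1+\eta_n)$, which gives the bound on $\mathcal O$ by (3). Since $\int_B|w|\,dV=1/n$, identity (5) gives
$$\mathcal E(F_n)\le D(F_n)+\frac1n+\frac{n+1}n(\eta_n+1-p_1).$$
This proves (20).

Suppose $d=(1-p)\log4$. Since $d>0$, we must have $p=\frac12$ and $d=\log2$. The bound
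$$\sum_i\phi(p_i)\ge\phi(p_1)-(1-p_1)\log\max(p_2,\eta_n)$$
then forces $p_2\to\frac12$. ∎

## 6. Proof of Theorem 2

The lower bounds are (1). Put $\kappa=2-2^q$, so that $n\kappa\to\log4$.

### The constant $C_{\rm HL}$

Suppose that, for some $\delta>0$ and along a sequence $n\to\infty$,
$$\mathcal E(F_n)\ge\Big(\frac1{\log4}+\delta\Big)nD(F_n)>0 .$$
By (6), $nD(F_n)$ is bounded. By (18), it is bounded away from $0$. So along a subsequence it converges to some $d\in(0,\infty)$. Then (20) gives $\limsup\mathcal E(F_n)\le d/\log4$ along a further subsequence, a contradiction.

### The constant $C_{\rm FJ}$

We show that, for large $n$, $D(F)>0$ implies $\kappa\,\mathcal O(F)<D(F)$. This also settles the equality case. If it fails, then by (3) there are sets $F=F_n$, along a sequence $n\to\infty$, with $V(F)=1$, $D(F)>0$ and
$$(1-\kappa)P(F)+\kappa\Gamma(F)\le1. \tag{21}$$

**Step 1: two distant halves.** As above, we may assume $nD(F)\to d\in(0,\infty)$. By Proposition 6, along a subsequence,
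$$d\le\log4\cdot\liminf\mathcal O(F)\le\log4\cdot\limsup\mathcal O(F)\le(1-p)\log4\le d .$$
So we are in its equality case. Thus $d=\log2$ and $\Gamma(F)\to\frac12$. Moreover $F$ contains two disjoint pieces of volume $\frac12+o(1)$, lying in balls $B_{1+o(1)}(y^1)$ and $B_{1+o(1)}(y^2)$.

Let $L=|y^1-y^2|$. Testing $\Gamma(F)$ at $y^1$ gives
$$\Gamma(F)\ge\frac12+\frac1{2(L+2)}-o(1).$$
Hence $L\to\infty$.

**Step 2: separating them.** For $2\le r\le L/2$ let
$$v(r)=V\big(F\setminus(B_r(y^1)\cup B_r(y^2))\big).$$
This function is absolutely continuous and nonincreasing, and $v(2)\to0$.

For large $n$, the inequality $-v'(r)\le v(r)+L^{-2}$ holds on a set of positive measure. Otherwise Gronwall's inequality would give $L^{-2}\le2e^{2-L/2}$, which is false for large $L$.

Cut $F$ at a generic such $r$ into $F^1=F\cap B_r(y^1)$, $F^2=F\cap B_r(y^2)$, and the remainder $F^3$. Let $v_i=V(F^i)$, labeled so that $v_1\ge v_2$. Then $v_1,v_2\to\frac12$, $v_3\to0$, and
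$$\sum_{i=1}^3P(F^i)=P(F)-\frac2nv'(r)\le P(F)+\frac2n(v_3+L^{-2}). \tag{22}$$

**Step 3: the larger piece.** By (22), $\sum_iS(F^i)\le\log2+o(1)$. By (19),
$$0\le n\big(P(F^1)-v_1^q\big)\le\log2-\phi(v_1)-\phi(v_2)+o(1)\longrightarrow0 .$$
So (18) applies to the rescaled set $v_1^{-1/n}F^1$. It shows that this set satisfies $\kappa\mathcal O\le D$ for large $n$. Scaling back,
$$(1-\kappa)P(F^1)+\kappa\Gamma(F^1)\ge v_1^q. \tag{23}$$

The supremum defining $\Gamma(F^1)$ may be restricted to $y\in\overline{B_r(y^1)}$, because projecting $y$ onto this ball does not increase its distance to any point of $F^1$. Every such $y$ is within distance $2L$ of every point of $F^2$. Therefore
$$\Gamma(F)\ge\Gamma(F^1)+\frac{qv_2}{2L}. \tag{24}$$

**Step 4: the contradiction.** Combine (22)–(24) with the isoperimetric inequality for $F^2$ and $F^3$:
$$(1-\kappa)P(F)+\kappa\Gamma(F)\ge\Big[v_1^q+(1-\kappa)v_2^q\Big]+\Big[(1-\kappa)v_3^q-\frac{2v_3}n\Big]+\Big[\frac{\kappa qv_2}{2L}-\frac2{nL^2}\Big].$$

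The function $x\mapsto(1-x)^q+(1-\kappa)x^q$ is concave. By the definition of $\kappa$, it equals $1$ at $x=0$ and at $x=\frac12$. Taking $x=v_2/(v_1+v_2)\le\frac12$ shows that the first bracket is at least $(v_1+v_2)^q\ge v_1+v_2$.

We have $v_3^q\ge v_3+\frac1n\phi(v_3)$, $v_3\to0$ and $\kappa=O(1/n)$. So the second bracket is at least $v_3$ for large $n$.

The third bracket is strictly positive for large $n$, since $L\to\infty$ and $n\kappa\to\log4$.

The sum therefore exceeds $v_1+v_2+v_3=1$. This contradicts (21). ∎
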